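\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{times,amsmath,amssymb,amsthm,enumitem}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newcommand{\defn}[1]{\textit{\textbf{\boldmath #1}}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\lev}{\operatorname{lev}}
\newcommand{\tp}{\operatorname{top}}
\newcommand{\Low}{\operatorname{Low}}
\newcommand{\sd}{\mathbin{\triangle}}

\title{Achieving Polylogarithmic Worst-Case Time\\ for Explicit Maximal Matching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the dynamic maximal matching problem, the edges of an $n$-vertex graph are inserted and deleted one at a time, and an algorithm must keep a matching to which no edge can be added. The algorithm is \emph{explicit} if it keeps a single matching and reports the changes to it after each update.

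Constant amortized update time has been known since 2016. Polylogarithmic worst-case time, however, has been achieved only by giving up either maximality or explicitness. For an explicit maximal matching in a general $m$-edge graph, the best worst-case bound has remained $O(\sqrt m)$.

We give an explicit randomized algorithm whose matching is always maximal, and which handles each update of an oblivious adversary in $O(\log^2 n)$ time with high probability. This also improves on the $O(\log^5 n)$ bound known for algorithms that are not explicit.

The algorithm adapts the one-shot smoothing that Bender, Farach-Colton, and Kuszmaul introduced for cup games. Random offsets that are never redrawn allow expensive repairs to run in the background, with only $O(\log n)$ vertices waiting at any time. A small temporary patch around these vertices then restores maximality.
\end{abstract}

\section{Introduction}

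A matching is \defn{maximal} if every edge of the graph has a matched endpoint. In the \defn{dynamic maximal matching problem}, a graph on $n$ vertices starts out empty. In each step an adversary inserts or deletes one edge, and the algorithm must then have a maximal matching of the new graph. As is usual for randomized algorithms, we take the adversary to be \defn{oblivious}, meaning that the updates are fixed in advance.

An algorithm is \defn{explicit} if it stores one matching and, after each update, lists the edges that entered and left it. This is what is needed when the matching represents an actual assignment, or is the input to another dynamic algorithm.

\paragraph*{\large Amortized and worst-case bounds.} Against an oblivious adversary, the amortized problem is settled. Baswana, Gupta, and Sen \cite{BGS} achieved $O(\log n)$ amortized time, and Solomon \cite{Sol} achieved $O(1)$. In both algorithms, a single update can take polynomial time.

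Neiman and Solomon \cite{NS} gave an explicit deterministic algorithm with worst-case time $O(\sqrt m)$, where $m$ is the number of edges. Two lines of work have since reached polylogarithmic worst-case time, each by relaxing the problem.

The first relaxes maximality. Charikar and Solomon \cite{CS} maintain an \emph{almost maximal} matching, which is maximal once a small fraction of the vertices is ignored. Arar et al.\ \cite{ACCSW}, building on \cite{BHN}, maintain a $(2+\varepsilon)$-approximate matching in $O_\varepsilon(\log^3 n)$ time.

The second relaxes explicitness. Bernstein, Forster, and Henzinger \cite{BFH} achieve $O(\log^5 n)$ time with high probability by running $\Theta(\log n)$ independent copies of an algorithm and pointing to a copy that is up to date. Consecutive answers may come from different copies, and may therefore differ in $\Omega(n)$ edges. (See \cite{BHNW} for a discussion of this distinction.) One can move gradually between two matchings while approximately preserving their size \cite{SS}, but that transformation does not preserve maximality.

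To our knowledge, it has remained open whether an explicit maximal matching can be maintained in polylogarithmic worst-case time, or even in time $o(\sqrt m)$.

\smallskip
\textbf{Our results.} We answer this question for oblivious adversaries.

\begin{thm}\label{thm:main}
For every constant $\gamma\ge 1$, there is an explicit randomized algorithm for dynamic maximal matching with the following guarantees. The matching is maximal after every update. For every fixed update sequence and every $t$, the $t$-th update takes $O(\log^2 n)$ time with probability at least $1-n^{-\gamma}$.
\end{thm}

The time bound includes reporting the changes, and it does not deteriorate with $t$. By a union bound, it holds with high probability for all updates of a polynomially long sequence at once. The matched vertices form a $2$-approximate vertex cover, which is therefore maintained explicitly within the same bound. The theorem makes no claim about adaptive adversaries, and we do not know whether $O(\log^2 n)$ is optimal.

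\paragraph*{\large Smoothing in cup games.} In a cup game, a filler pours water into cups while an emptier tries to keep every cup low. Bender, Farach-Colton, and Kuszmaul \cite{BFK} give each cup a random initial offset, and arrange that the emptier never disturbs it. The number of thresholds that the filler crosses in any window of time is then a sum of independent random variables. If many cups are \emph{active}, then some window, called a \emph{backlog witness}, must contain an unlikely number of crossings. Hence few cups are active, and what remains is a game on a tiny instance.

\smallskip
\textbf{Relationship with our results.} We follow the same plan. Our offsets belong to edges, and they determine which updates can create expensive work. Our active cups are the vertices waiting for that work to be done. Two further issues arise. Work comes at $\Theta(\log n)$ different scales, and finishing it at one scale creates more at the smaller ones, so our backlog witness consists of one window per scale. Moreover, even one active vertex can violate maximality, and it may have $\Omega(n)$ neighbors, so we must repair the matching around it without examining its neighborhood.

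\paragraph*{\large Other related work.} Several of our ingredients are standard. Reducing degrees by matching randomly sampled edges goes back to parallel algorithms \cite{II,LMSV,BFS}. Fixed random edge ranks were used for dynamic matching in \cite{BDHSS}, and were grouped into geometric ranges in \cite{BLM}. Vertex levels, and the idea of taking a partner from a lower level, come from \cite{BGS,Sol}. Charikar and Solomon \cite{CS} run background schedulers at each level and keep a list of vertices whose data is out of date.

For deterministic algorithms, the best amortized bound is $n^{1/2+o(1)}$, due to Chuzhoy, Khanna, and Song \cite{CKS}, improving on \cite{BBKS}. Worst-case time for $(2+\varepsilon)$-approximate vertex cover and for set cover is studied in \cite{BHN,BHNW,SUZ}. Recent work on set cover also bounds the worst-case number of changes to the solution \cite{SU,BCP}.

\section{Preliminaries}

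\noindent\textbf{The model.} Step $t\ge1$ inserts or deletes an edge $e_t$, and produces a simple graph $G_t$ on $V=[n]$. An edge that is deleted and later reinserted counts as a new edge, so each edge is updated at most twice. We write $V(M)$ for the vertices covered by a matching $M$, and $\sd$ for symmetric difference. If $S$ is a set kept by the algorithm, then $S(t)$ is its value at the end of step $t$.

We use a RAM with $\Theta(\log n)$-bit words that can draw a uniformly random integer from a given range in constant time. An $n\times n$ table of edge pointers answers adjacency queries. The data structures take $O(n^2)$ words and are initialized before the first update.

\smallskip
\noindent\textbf{Parameters.} Let $L=\lceil\log_4 n\rceil$, and let $K=\Theta(\log n)$ be an integer whose hidden constant is sufficiently large in terms of $\gamma$. For each \defn{level} $i\in\{0,\dots,L\}$, put
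\[
D_i=64K\cdot4^i .
\]
Note that $D_L\ge n$. For $i\ge1$, the \defn{ticks} of level $i$ are the odd multiples of $4^{i-1}$. Consecutive ticks are $T_i=4^i/2$ steps apart. Each step is a tick of at most one level, and every tick of a level above $i$ is a multiple of $2T_i$.

\smallskip
\noindent\textbf{Offsets and classes.} There are $C=KL+1$ \defn{classes}, numbered $1,\dots,C$. The first $K$ classes have level $L$, the next $K$ have level $L-1$, and so on down to level $1$. Class $C$ has level $0$. Partition $[0,1)$ into consecutive half-open intervals, one per class. A class of level $i\ge1$ gets length $1/D_i$, and class $C$ gets the rest, which is more than $1/2$.

When an edge $e$ is inserted, it receives an independent \defn{offset} $r_e$, chosen uniformly among the multiples of $1/D_L$ in $[0,1)$. The class of $e$ is the one whose interval contains $r_e$, and $\lev(e)$ is the level of that class. Thus
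\begin{equation}\label{eq:lev}
\Pr[\lev(e)=i]=K/D_i=4^{-i}/64\qquad(1\le i\le L).
\end{equation}

Let $\cF_c$ be the $\sigma$-field that reveals which edges belong to each of the classes $1,\dots,c-1$. Suppose $c$ has level $i\ge1$. Conditioned on $\cF_c$, the remaining edges belong to class $c$ independently, each with the same probability
\begin{equation}\label{eq:q}
q_c\in[1/D_i,\;2/D_i].
\end{equation}

\section{Technical Overview}

\paragraph*{A matching that is allowed to lag.} One can build a maximal matching by going through the classes in order and matching greedily within each. With high probability, the vertices that are still free upon reaching level $i$ induce a graph of maximum degree at most $D_i$. Passing a vertex from level $i$ to level $i-1$ therefore costs about $D_i$ time, which may be far more than one step can afford.

In Section~\ref{sec:lag}, we place a queue between each pair of consecutive levels. A vertex whose status changes at level $i$ waits in that level's queue, which serves one vertex every $T_i$ steps. Since $D_i/T_i=O(\log n)$, this will cost $O(\log n)$ time per level per step. The result is a matching $M$ that is maximal except around the waiting vertices.

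\paragraph*{Bounding the number of active vertices.} An update can disturb level $i$ only if its edge has level at least $i$. This event depends only on the offset of the edge, whatever the algorithm has done since the edge was inserted. The disturbance also does not grow as it passes from class to class. In Section~\ref{sec:active}, we combine these facts with a backlog witness to show that the queues together hold $O(\log n)$ vertices with high probability.

\paragraph*{Working with stale information.} A vertex cannot promptly tell all of its neighbors that its level has changed. In Section~\ref{sec:impl}, each edge keeps possibly stale records of the levels of its endpoints. Two inequalities limit how wrong the records can be, and they suffice to maintain $M$ in $O(\log^2 n)$ time per step.

\paragraph*{Restoring maximality.} Every free vertex that is not waiting has level $0$. If a waiting free vertex has few neighbors at lower levels, it can check them all. If it has many, it takes one as its partner, and passes the problem to that neighbor's former partner. The level drops each time, so this ends after $O(\log n)$ moves. In Section~\ref{sec:patch}, we build such a patch afresh after every step. The patch never influences $M$, so it does not affect the preceding analysis.

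\section{A Smoothed Matching that Is Allowed to Lag}\label{sec:lag}

In this section we define the matching $M$, leaving its implementation to Section~\ref{sec:impl}.

\smallskip
\noindent\textbf{The Algorithm.} We keep vertex sets $V=U_L\supseteq\dots\supseteq U_0$ and a matching $M_c$ for each class $c$. Each level $i\ge1$ also has a set $F_i$ and a \defn{queue} $Q_i$, at most one of whose vertices is \defn{in service}. Initially $U_i=F_i=V$, and all matchings and queues are empty.

To \defn{repair} class $c$ on a vertex set $W_c$, first remove from $M_c$ every edge that has been deleted from the graph or has an endpoint outside $W_c$. Then, as long as some edge of class $c$ has both endpoints in $W_c\setminus V(M_c)$, add the lexicographically smallest such edge to $M_c$.

In step $t$, after applying the update to the graph, we do the following for $i=L,L-1,\dots,1$.
\begin{enumerate}[label=(\alph*)]
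\item Repair the classes of level $i$ in order. The first is repaired on $W_c=U_i$, and each later one on $W_c=W_{c-1}\setminus V(M_{c-1})$. Let $F_i$ be the set of vertices of $U_i$ that these classes leave unmatched, and let $\Gamma_i=F_i\sd F_i(t-1)$.
\item Set $U_{i-1}\leftarrow U_{i-1}\cap F_i$ and $Q_i\leftarrow(Q_i\cup\Gamma_i)\cap U_i$. If the vertex in service at level $i$ lies in $\Gamma_i$ or outside $U_i$, then its service is \defn{aborted}.
\item Suppose $t$ is a tick of level $i$. If a vertex $v$ is in service, then its service \defn{completes}: remove $v$ from $Q_i$, and add it to $U_{i-1}$ if $v\in F_i$. After that, if $Q_i$ is nonempty, its smallest vertex begins service.
\end{enumerate}
Finally, we repair class $C$ on $W_C=U_0$.

Let $M=\bigcup_c M_c$. The \defn{level} of a vertex is $\ell(v)=\min\{i:v\in U_i\}$. A vertex is \defn{active} if it belongs to $X=Q_1\cup\dots\cup Q_L$.

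\smallskip
\noindent\textbf{Analysis of the Algorithm.} We begin with three properties that hold for every choice of offsets.

\begin{lem}\label{lem:structure}
At the end of each step, $M$ is a matching and the following hold.
\begin{enumerate}[label=(\roman*)]
\item Every vertex of $Q_i$ has level $i$, and both endpoints of each $e\in M$ have level $\lev(e)$.
\item No edge of a class before $c$ has both endpoints in $W_c$.
\item The inactive vertices outside $V(M)$ have level $0$ and form an independent set.
\end{enumerate}
\end{lem}
\begin{proof}
We claim that, for every $i\ge1$,
\[
U_{i-1}\subseteq F_i\subseteq U_{i-1}\cup Q_i
\qquad\text{and}\qquad
Q_i\subseteq U_i\setminus U_{i-1}.
\]
This holds initially. A vertex that enters $F_i$ was not in $U_{i-1}$, and rule (b) puts it in $Q_i$. A vertex that leaves $F_i$ is not in $U_{i-1}$ after rule (b). Rule (b) also removes from $Q_i$ exactly the vertices outside $U_i$. Rule (c) moves the vertex that it removes from $Q_i$ into $U_{i-1}$ exactly when that vertex is in $F_i$. This proves the claim.

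It follows that $W_{c+1}\subseteq W_c\setminus V(M_c)$ for all $c<C$, so $M$ is a matching. An endpoint of a level-$i$ edge of $M$ lies in $U_i$, and lies outside $F_i\supseteq U_{i-1}$ if $i\ge1$. This gives (i). Part (ii) holds because each $M_{c'}$ is maximal among the class-$c'$ edges inside $W_{c'}$.

A vertex outside $V(M)$ of level $i\ge1$ lies in $F_i\setminus U_{i-1}\subseteq Q_i$, so it is active. A vertex outside $V(M)$ of level $0$ lies in $W_c\setminus V(M_c)$ for every $c$, so no edge of any class joins two such vertices. This gives (iii).
\end{proof}

\begin{lem}\label{lem:oneway}
Let $c$ be a class of level $i$. For every $t$, the sets $W_c(t)$, $U_i(t)$, and $Q_{i+1}(t),\dots,Q_L(t)$ are $\cF_c$-measurable.
\end{lem}
\begin{proof}
The update sequence and the ticks are fixed. The history of $M_{c'}$ is determined by the history of $W_{c'}$ and by which edges have class $c'$. The histories of $Q_j$ and $U_{j-1}$ are determined by those of $U_j$ and $F_j$. The lemma follows by induction on the classes, starting from $W_1=U_L=V$.
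\end{proof}

The next lemma is a version of the familiar fact that removing a vertex changes a greedy matching along a single alternating path. Fix a step $t$, and write $\Delta_c=W_c(t)\sd W_c(t-1)$. Let $Z_c$ consist of the vertices of $W_c(t)$ that either are new to $W_c$ or lose their $M_c$-edge in the removal phase of the repair.

\begin{lem}\label{lem:changes}
For every class $c$, we have $|\Delta_c|\le3$ and $|Z_c|\le3$, and every edge other than $e_t$ that is added to $M_c$ has an endpoint in $Z_c$. For every level $i\ge1$,
\[
|\Gamma_i|\le 2\cdot\mathbf 1[\lev(e_t)\ge i]+\mathbf 1[2T_i\text{ divides }t].
\]
\end{lem}
\begin{proof}
Let $B=W_c(t-1)\setminus V(M_c(t-1))$, and let $B'$ denote $W_c(t)\setminus V(M_c)$ as it evolves during the repair. After the removal phase, $B'\setminus B=Z_c$. At that point, each vertex of $B\sd B'$ is of one of the following kinds:
\begin{itemize}[noitemsep]
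\item a vertex that entered $W_c$;
\item a vertex of $B$ that left $W_c$;
\item the former partner of a matched vertex that left $W_c$;
\item an endpoint of $e_t$, if $e_t$ was deleted from $M_c$.
\end{itemize}
The first three kinds are charged to distinct members of $\Delta_c$.

Now consider adding an edge other than $e_t$. It was present in $G_{t-1}$, so its endpoints are not both in $B$, and one of them is in $Z_c$. Removing that endpoint from $B'$ decreases $|B\sd B'|$ by one, and removing the other increases it by at most one. Adding a newly inserted $e_t$ increases $|B\sd B'|$ by at most two. Hence both $|Z_c|$ and the final value of $|B\sd B'|$ are at most
\[
|\Delta_c|+2\cdot\mathbf 1[e_t\text{ has class }c].
\]

Between levels, rule (b) removes from $U_{i-1}$ only vertices of $\Gamma_i$, and rule (c) adds at most one vertex. So the number of changes starts at $|\Delta_1|=0$, grows by at most two at the class of $e_t$, grows by at most one just after the unique level (if any) that ticks at $t$, and otherwise does not grow. A level above $i$ can tick only if $2T_i$ divides $t$.
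\end{proof}

Although the sets $U_i$ depend on the history of the algorithm, they still induce graphs of small degree.

\begin{lem}\label{lem:degree}
Fix $t$. With probability at least $1-nL(1-2^{-10})^K$, the graph $G_t[U_i(t)]$ has maximum degree at most $D_i$ for every $i$.
\end{lem}
\begin{proof}
All sets are taken at the end of step $t$. The bound is trivial for $i=L$. Fix $i\ge1$ and a vertex $v$. Call $v$ \emph{heavy} at a class $c$ of level $i$ if $G_t[U_i]$ has maximum degree at most $D_i$, and $v$ is a vertex of $G_t[W_c]$ with degree more than $D_i/4$. By Lemma~\ref{lem:oneway}, this event is $\cF_c$-measurable.

Condition on $\cF_c$, and suppose $v$ is heavy at $c$. By Lemma~\ref{lem:structure}(ii) and \eqref{eq:q}, the edges of $G_t[W_c]$ have class $c$ independently with probability $q_c$. Call one of them \emph{isolated} if it has class $c$ and no adjacent edge of $G_t[W_c]$ does. At most one edge at $v$ is isolated, so the probability that there is one is at least
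\[
\frac{D_i}{4}\,q_c(1-q_c)^{2D_i}\ \ge\ \frac14\Bigl(1-\frac2{D_i}\Bigr)^{2D_i}\ \ge\ \frac14\cdot4^{-4}=2^{-10}.
\]
An isolated edge belongs to every maximal matching of the class-$c$ edges inside $W_c$, and in particular to $M_c$.

Therefore the probability that $v$ is heavy and stays unmatched at all $K$ classes of level $i$ is at most $(1-2^{-10})^K$. If the degree bound holds for $U_i$ and fails for $U_{i-1}\subseteq F_i$, then this event occurs for some $v$. A union bound over $v$ and $i$ completes the proof.
\end{proof}

\section{Bounding the Number of Active Vertices}\label{sec:active}

The goal of this section is to bound the total length of the queues.

\begin{prop}\label{prop:active}
For every step $t$ and every $y\ge0$, we have $\Pr\bigl[|X(t)|\ge23L+4y\bigr]\le2^{-y}$.
\end{prop}

Fix $t$. For a level $i\ge1$ and an integer $k\ge1$, let $A_i(k)$ be the number of steps $s\ge1$ in the window $(t-kT_i,\,t]$ with $\lev(e_s)\ge i$. This quantity depends only on the offsets. Adapting the terminology of \cite{BFK}, we call a vector $(k_1,\dots,k_L)$ of positive integers a \defn{height-$x$ backlog witness} if
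\[
2\sum_{i=1}^L A_i(k_i)\ \ge\ x+\frac12\sum_{i=1}^L k_i .
\]

\begin{lem}\label{lem:witness}
If $|X(t)|\ge3L+x$, then there is a height-$x$ backlog witness.
\end{lem}
\begin{proof}
Fix a level $i\ge1$. In any step, $|Q_i|$ grows by at most $|\Gamma_i|$. In a step in which the service of a vertex $v$ at level $i$ is aborted or completes, $|Q_i|$ grows by at most $|\Gamma_i|-1$. Indeed, either $v$ leaves $Q_i$, or $v$ is a member of $\Gamma_i$ that was already in $Q_i$.

Let $t_0\le t$ be the last tick of level $i$ at the end of which $Q_i$ is empty. We regard the queue as empty at all times before step $1$, including the negative ticks, so $t_0$ exists. Let $k_i-1$ be the number of ticks of level $i$ in $(t_0,t]$. Then $t-t_0<k_iT_i$. A service begins at each of these ticks, and it is aborted or completes by the next one. Hence at least $k_i-2$ services end during $(t_0,t]$.

The interval $(t_0,t]$ contains at most $(k_i+1)/2$ multiples of $2T_i$. By Lemma~\ref{lem:changes},
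\[
|Q_i(t)|\ \le\ 2A_i(k_i)+\frac{k_i+1}{2}-(k_i-2)\ \le\ 2A_i(k_i)-\frac{k_i}2+3 .
\]
Summing over $i$ proves the lemma.
\end{proof}

\begin{lem}\label{lem:witnessprob}
A fixed vector $(k_1,\dots,k_L)$ with sum $k$ is a height-$x$ backlog witness with probability at most $2^{-x/4-k/16}$.
\end{lem}
\begin{proof}
Write $Y=\sum_iA_i(k_i)=\sum_eY_e$, where $Y_e$ is the contribution of the updates to edge $e$. Each $Y_e$ is a function of $r_e$ alone, so these variables are independent.

Consider an edge $e$ that is updated in at least one of the windows $(t-k_iT_i,t]$, and let $j$ be the smallest index of such a window. The edge is updated at most twice, and it contributes only to terms with $j\le i\le\lev(e)$. Thus $Y_e=0$ if $\lev(e)<j$, and $Y_e\le2(\lev(e)-j+1)$ otherwise. By \eqref{eq:lev},
\[
\E\bigl[2^{Y_e/2}\bigr]\ \le\ 1+\sum_{i\ge j}\frac{4^{-i}}{64}\,2^{\,i-j+1}\ \le\ 1+\frac{4^{-j}}{16}.
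\]
At most $k_jT_j=k_j4^j/2$ edges have a given index $j$. Therefore
\[
\E\bigl[2^{Y/2}\bigr]\le e^{k/32}\le2^{k/16}.
\]
A witness satisfies $Y/2\ge x/4+k/8$, so the lemma follows from Markov's inequality.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:active}]
Take $x=20L+4y$. By Lemmas~\ref{lem:witness} and~\ref{lem:witnessprob}, the probability is at most
\[
2^{-x/4}\Bigl(\sum_{k\ge1}2^{-k/16}\Bigr)^L\ \le\ 2^{-5L-y}\cdot32^L\ =\ 2^{-y}.\qedhere
\]
\end{proof}

Call step $t$ \defn{good} if $|X(t)|\le K$ and each $G_t[U_i(t)]$ has maximum degree at most $D_i$. Times $t\le0$ count as good. By Lemma~\ref{lem:degree}, Proposition~\ref{prop:active}, and the choice of $K$,
\begin{equation}\label{eq:good}
\Pr[\text{step $t$ is not good}]\le n^{-\gamma}/5\qquad\text{for every }t.
\end{equation}

\section{Working with Stale Information}\label{sec:impl}

We now implement the algorithm of Section~\ref{sec:lag}. The implementation always computes exactly the sets defined there, and only its running time can be affected by bad luck.

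\begin{prop}\label{prop:impl}
One can maintain $M$, $X$, and the vertex levels so that any fixed step takes $O(\log^2n)$ time with probability at least $1-\frac45n^{-\gamma}$. Within this time, one can also maintain for each vertex $v$ an array $\Low(v)$ of neighbors of $v$, such that the following always hold.
\begin{enumerate}[label=(\roman*)]
\item Every neighbor of $v$ of level $0$ is in $\Low(v)$.
\item Every inactive $w\in\Low(v)$ satisfies $\ell(w)<\ell(v)$ or $\ell(w)=0$.
\end{enumerate}
\end{prop}

\noindent\textbf{The Data Structure.} Each vertex stores its level and its edge in $M$. During a step it may briefly hold two such edges: a new one, and an old one whose class has not yet been repaired. When a vertex of level below $i$ is matched by a class of level $i$, we immediately raise its level to $i$, put it in $Q_i$, and remove it from any other queue. Rule (b) would make the same changes later in the step. A level decreases only when a service completes.

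Consequently, while a class $c$ of level $i$ is being repaired, the sets $U_i=\{v:\ell(v)\le i\}$ and $Q_{i+1},\dots,Q_L$ already have their final values for the step. A vertex is in $W_c$ exactly when its level is at most $i$ and no earlier class matches it, which can be tested in constant time. We save the old level and edge of each vertex modified during the step, so membership in the previous step's sets can also be tested in constant time.

Each vertex $v$ has an \defn{announced level} $a(v)$, initially $0$. It changes only when $v$ begins service at some level $i$. It is then set to $i-1$ if $v\in F_i$, and to $i$ otherwise. If the service completes, then the membership of $v$ in $F_i$ has not changed in the meantime, so the resulting level of $v$ is $a(v)$. A vertex whose level rises is active afterwards, and it becomes inactive only by completing a service. Hence
\begin{equation}\label{eq:announce}
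a(v)\le\ell(v)\ \text{ always, with equality if $v$ is inactive.}
\end{equation}

Each edge $e=vw$ stores two \defn{records} $\lambda_e(v)$ and $\lambda_e(w)$, the larger of which is denoted by $\tp(e)$. To \defn{refresh} $e$ is to set these records to $a(v)$ and $a(w)$. An edge is refreshed when it is inserted. Each vertex $v$ keeps the following.
\begin{itemize}
\item For each level $j$, a \defn{bucket} of incident edges with $\tp(e)=j$, and in addition a \defn{to-do list}. Each incident edge is either in its bucket or in the to-do list.
\item For each class $c$, a \defn{class list} of the incident class-$c$ edges with $\tp(e)\le\lev(e)$.
\item The array $\Low(v)$ of those neighbors $w$ for which $e=vw$ satisfies $\lambda_e(w)<\lambda_e(v)$ or $\lambda_e(w)=0$.
\end{itemize}
The lists are doubly linked, each edge points to its entries, and an array entry is deleted by moving the last entry into its place. A refresh updates these structures at both endpoints, and in particular puts the edge into the correct bucket at both. Refreshing or deleting an edge takes $O(1)$ time.

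When $v$ begins service at level $i$, we splice its buckets $0,\dots,i$ into its to-do list, in $O(L)$ time. In each later step of the service, between rules (b) and (c), we refresh $256K$ edges of the to-do list, or all of them if there are fewer. Just before the service completes, we refresh any that remain. If the service is aborted, the to-do list is left as it is. The next service of $v$ is then at level $i$ or higher. Thus, whenever $v$ begins service at a level $i$, its to-do list consists of exactly its edges with $\tp(e)\le i$.

\smallskip
\noindent\textbf{Analysis of the Data Structure.} The next lemma limits the error in the records.

\begin{lem}\label{lem:records}
At all times, each edge $e=vw$ satisfies the following, for both orders of its endpoints:
\begin{align}
\lambda_e(v)&\le\max\{\ell(v),\ \lambda_e(w)-1\},\label{eq:high}\\
\ell(v)&\le\max\{\lambda_e(v),\ \lambda_e(w)-1\}\qquad\text{if $v$ is inactive.}\label{eq:low}
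\end{align}
\end{lem}
\begin{proof}
By \eqref{eq:announce}, both inequalities hold just after a refresh. Raising $\ell(v)$ preserves \eqref{eq:high}, and it leaves $v$ active. The only remaining event that could violate either inequality is the completion of a service of $v$, say at level $i$.

If $e$ has been refreshed since that service began, then $\lambda_e(v)=a(v)$ is the new level of $v$, and both inequalities hold. Otherwise $e$ was not in the to-do list, so $\tp(e)\ge i+1$. Before the completion, \eqref{eq:high} gave $\lambda_e(v)\le\max\{i,\lambda_e(w)-1\}$. It follows that $\lambda_e(w)=\tp(e)\ge i+1$, and so $\lambda_e(w)-1$ is at least as large as both $\lambda_e(v)$ and $i$. The new level of $v$ is at most $i$, so both inequalities hold.
\end{proof}

\begin{lem}\label{lem:lists}
The arrays $\Low(v)$ satisfy (i) and (ii) of Proposition~\ref{prop:impl}. Moreover, if both endpoints of an edge $e$ have level at most $i$, then $\tp(e)\le i$. Conversely, if $\tp(e)\le i$, then both endpoints lie in
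\[
U_i^+=U_i\cup Q_{i+1}\cup\dots\cup Q_L .
\]
\end{lem}
\begin{proof}
Let $e=vw$. By \eqref{eq:high},
\begin{equation}\label{eq:top}
\lambda_e(v)\ge\lambda_e(w)\quad\text{implies}\quad\lambda_e(v)\le\ell(v).
\end{equation}
Hence $\tp(e)\le\max\{\ell(v),\ell(w)\}$. By \eqref{eq:low}, an inactive endpoint has level at most $\tp(e)$. An active vertex of level above $i$ lies in one of $Q_{i+1},\dots,Q_L$. This proves the statements about $\tp(e)$.

If $\ell(w)=0$, then \eqref{eq:high} gives $\lambda_e(w)\le\max\{0,\lambda_e(v)-1\}$, so $w\in\Low(v)$. This is (i).

Now let $w\in\Low(v)$ be inactive. If $\lambda_e(w)<\lambda_e(v)$, then \eqref{eq:low} and \eqref{eq:top} give $\ell(w)\le\lambda_e(v)-1<\ell(v)$. Otherwise both records are $0$, and \eqref{eq:low} gives $\ell(w)=0$. This is (ii).
\end{proof}

We can now describe how a class $c$ is repaired. The set $\Delta_c$ has at most three vertices and is passed along from class to class. Given $\Delta_c$, the removal phase and the computation of $Z_c$ take constant time. By Lemmas~\ref{lem:changes} and~\ref{lem:lists}, every edge that the repair adds is either $e_t$ or lies in the class-$c$ list of a vertex of $Z_c$. At most four edges are added, so five passes over these lists suffice. The next set of changes is then found in constant time, by examining $\Delta_c$, the endpoints of the edges added and removed, and any vertex whose service completes.

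Although a single class list may be long, the lists scanned in one step have constant average length.

\begin{lem}\label{lem:scan}
Fix $t$. Except with probability $2^{-KL}$, the following holds: if steps $t-1$ and $t$ are good, then the repairs in step $t$ take $O(KL)$ time.
\end{lem}
\begin{proof}
In a good step, Lemma~\ref{lem:lists} bounds each list scanned for class $C$ by $D_0+K=O(K)$. So consider a class $c$ of level $i\ge1$. For a vertex $v$, let $E_c(v)$ consist of
\begin{itemize}[noitemsep]
\item the edges of $G_{t-1}[U_i(t-1)]$ at $v$, and
\item if $v\in U_i(t)$, the edges of $G_t$ from $v$ to $U_i^+(t)$.
\end{itemize}
Let $d_c(v)$ be the number of class-$c$ edges in $E_c(v)$. By Lemma~\ref{lem:lists}, the list scanned at a vertex $v\in Z_c$ has length at most $d_c(v)$.

Let $S_c$ consist of $\Delta_c$ and the endpoints of $e_t$, so that $|S_c|\le5$. Call $v$ \emph{near} if $v\in S_c$, or if $uv$ is a class-$c$ edge of $E_c(u)$ for some $u\in S_c$. Every vertex of $Z_c$ is near. Define $R_c$ to be the maximum of $d_c(v)$ over near vertices, except that $R_c=0$ if some set $E_c(v)$ has more than $3D_i$ edges. This exception does not occur when steps $t-1$ and $t$ are good, and the repair of class $c$ then takes $O(1+R_c)$ time.

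By Lemma~\ref{lem:oneway}, the sets $S_c$ and $E_c(v)$ are $\cF_c$-measurable, so $R_c$ is $\cF_{c+1}$-measurable. Condition on $\cF_c$, and suppose that the exception does not occur. By \eqref{eq:q}, for every $v$ and every edge $uv$,
\begin{gather*}
\E\bigl[2^{d_c(v)}\mid\cF_c\bigr]\le(1+q_c)^{3D_i}\le e^6,\\
\E\bigl[\mathbf 1[uv\text{ has class }c]\cdot2^{d_c(v)}\mid\cF_c\bigr]\le2q_c\,e^6 .
\end{gather*}
Bounding the maximum by a sum gives
\[
\E\bigl[2^{R_c}\mid\cF_c\bigr]\ \le\ 5\bigl(e^6+3D_i\cdot2q_c\,e^6\bigr)\ \le\ 65e^6\ <\ 2^{15}.
\]
The same bound is trivial if the exception occurs. Conditioning on the classes one at a time yields $\E\bigl[2^{\sum_{c<C}R_c}\bigr]\le2^{15KL}$. By Markov's inequality, $\sum_{c<C}R_c\le16KL$ except with probability $2^{-KL}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:impl}]
Properties (i) and (ii) were proved in Lemma~\ref{lem:lists}. Fix a step $t$. Assume that steps $t-1$ and $t$ are good, and that the conclusion of Lemma~\ref{lem:scan} holds. If $t$ is a tick of a level $i$, assume also that step $t-T_i$ is good. By \eqref{eq:good} and the choice of $K$, these assumptions fail with probability at most $\frac35n^{-\gamma}+2^{-KL}\le\frac45n^{-\gamma}$.

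The repairs take $O(KL)$ time. Finding the class of a new edge, applying rule (b), and performing the scheduled refreshes take $O(KL)$ time in total. At most one service begins, and choosing its vertex and splicing the buckets take $O(K+L)$ time.

It remains to account for the extra refreshes made just before a service completes. If the service of $v$ at level $i$ completes in step $t$, then it began in step $t-T_i$. By Lemma~\ref{lem:lists}, the to-do list then contained only edges from $v\in U_i$ to $U_i^+$. That step was good, so there were at most $D_i+K\le2D_i$ of them. No edge joins the list during the service, and the scheduled refreshes can handle $256K\cdot T_i=2D_i$ edges. So no extra refreshes are needed, and the step takes $O(KL)=O(\log^2n)$ time.
\end{proof}

\section{Restoring Maximality}\label{sec:patch}

In this section we turn $M$ into the maximal matching $N$ that the algorithm outputs, and we complete the proof of Theorem~\ref{thm:main}.

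\smallskip
\noindent\textbf{The Algorithm.} At the end of each step, we start from $N=M$ with no vertex marked. A vertex is \defn{available} if it is inactive and unmarked. Place a \defn{token} on each active vertex outside $V(M)$. While tokens remain, remove a token from a vertex $v$ of the highest level that has one, and make one of the following moves.
\begin{itemize}
\item \emph{Scan.} If $\ell(v)=0$ or $|\Low(v)|\le6|X|$, search $\Low(v)$ for an available vertex $w\notin V(M)$. If there is one, mark it and add $vw$ to $N$. Otherwise, declare $v$ \defn{stranded}.
\item \emph{Steal.} In all other cases, draw uniformly random entries of $\Low(v)$ until an available vertex $w$ is found, and mark $w$. If $w$ has a partner $z$ in $M$, then mark $z$, remove $wz$ from $N$, and place a token on $z$. Add $vw$ to $N$.
\end{itemize}
When no tokens remain, go through all pairs of stranded vertices, and match each pair that is adjacent and still free. We call this whole computation the \defn{patch}.

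\smallskip
\noindent\textbf{Analysis of the Algorithm.} We first bound the running time, and then prove maximality.

\begin{lem}\label{lem:patchtime}
The patch terminates with probability one. Conditioned on any choice of offsets for which the step is good, it takes $O(\log^2n)$ time with probability at least $1-e^{-KL}$.
\end{lem}
\begin{proof}
Each initial token starts a \emph{chain} of moves, so there are at most $|X|$ chains. In a steal, $\ell(v)\ge1$ and $w$ is inactive, so Proposition~\ref{prop:impl}(ii) gives $\ell(w)<\ell(v)$. If $w$ has a partner $z$, then $\ell(z)=\ell(w)$ by Lemma~\ref{lem:structure}(i). Hence each chain has at most $L$ steals and at most one scan. Moreover, tokens are removed in non-increasing order of level.

Consider the moment at which $v$ is about to steal. A past move that is not the latest move of its chain marked two vertices, whose level equals that of a token that has already been removed. Their level is therefore at least $\ell(v)$. So at most $2|X|$ marked vertices have level below $\ell(v)$. Every inactive member of $\Low(v)$ has level below $\ell(v)$, and thus at most $3|X|$ members of $\Low(v)$ are unavailable. Since $|\Low(v)|>6|X|$, each draw succeeds with probability at least $1/2$, whatever happened before. This proves termination.

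In a good step, $|X|\le K$, so there are at most $KL$ steals. By Hoeffding's inequality, they use at most $8KL$ draws except with probability $e^{-KL}$. A scan at a positive level reads at most $6K$ entries. A scan at level $0$ reads at most $D_0+K$ entries, by Proposition~\ref{prop:impl}(ii). There are at most $K$ scans and at most $K$ stranded vertices. Keeping the tokens in one list per level, the total time is $O(KL+K^2)=O(\log^2n)$.
\end{proof}

\begin{lem}\label{lem:maximal}
When the patch ends, $N$ is a maximal matching.
\end{lem}
\begin{proof}
A vertex that holds a token is free in $N$. It is also active or marked, so no other move selects it. Whenever an edge of $M$ is removed from $N$, both of its endpoints are marked. Hence an available vertex has the same partner, if any, in $N$ as in $M$. It follows that every move keeps $N$ a matching, and that an edge added by the patch is never removed.

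Call a vertex \emph{spare} if it is inactive and outside $V(M)$. Every vertex that receives a token ends up matched or stranded, and every marked spare vertex is matched. So a vertex that is free at the end is either stranded, or is spare and was available throughout.

Two spare vertices are not adjacent, by Lemma~\ref{lem:structure}(iii). Two free stranded vertices are not adjacent, because of the final pass. Finally, suppose that a stranded vertex $v$ has a spare neighbor $w$ that was available throughout. Then $\ell(w)=0$ by Lemma~\ref{lem:structure}(iii), so $w\in\Low(v)$ by Proposition~\ref{prop:impl}(i). The scan at $v$ would therefore have found a partner, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We store $N$ in its own array of partners, which the data structure for $M$ never reads. In each step, we first update $M$. We then reset $N$ to agree with $M$ and clear the marks. This requires visiting only the vertices touched by the previous patch or by the update to $M$. Finally, we run the new patch and report the net changes to $N$, all of which are at vertices visited in this step. By Lemma~\ref{lem:maximal}, the reported matching is always maximal.

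The time for step $t$ is proportional to the time for updating $M$, plus the size of the previous patch, plus the time for the new patch. Suppose that the assumptions in the proof of Proposition~\ref{prop:impl} hold. Then the first term is $O(\log^2n)$. Step $t-1$ is good, so the previous patch touched $O(KL)$ vertices. Step $t$ is good, so Lemma~\ref{lem:patchtime} applies to the new patch. Hence step $t$ takes $O(\log^2n)$ time, except with probability
\[
\tfrac45n^{-\gamma}+e^{-KL}\le n^{-\gamma}.\qedhere
\]
\end{proof}

\end{document}
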